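\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper, total={6in, 8.5in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\I}{I^{\#}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\mer}{\mathfrak{m}}
\newcommand{\lon}{\mathfrak{l}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{Framed instanton homology of Seifert fibered spaces\\ and vector bundles on a cuspidal cubic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We compute the mod 2 framed instanton homology of every closed oriented Seifert fibered 3-manifold, for every $SO(3)$ bundle. When the base is a sphere, it is the cohomology of a tensor product of stable vector bundles on the cuspidal cubic curve over $\F_2$, with one factor for each Seifert pair. Other base surfaces are reached by a gluing formula that holds for all 3-manifolds with torus boundary.
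\end{abstract}

\section{Introduction}

Let $Y$ be a closed, oriented and connected 3-manifold, and let $\lambda\subset Y$ be a mod 2 one-cycle, dual to $w_2$ of an $SO(3)$ bundle. Connect summing with a non-trivial bundle over $T^3$ produces a non-trivial admissible bundle, and Floer's construction then yields the \emph{framed instanton homology} $\I(Y,\lambda)$ of \cite{km,scaduto}. Unless stated otherwise, we take coefficients in the field $\F$ with two elements.

Suppose that $Y$ is Seifert fibered, with invariants $(\Sigma;(\alpha_1,\beta_1),\ldots,(\alpha_r,\beta_r))$. Here $\Sigma$ is a closed connected surface, possibly non-orientable, $r\geq 1$, and each pair is coprime with $\alpha_i\geq 1$. Thus $Y$ is obtained from the circle bundle with oriented total space over $\Sigma$ minus $r$ disks by Dehn filling along the curves $\alpha_i\cdot(\text{section})+\beta_i\cdot(\text{fiber})$. Let $h_i$ be the core of the $i$th filling. These cores span the kernel of $H_1(Y;\F)\to H_1(\Sigma;\F)$. Write
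\[
    m=\dim H_1(\Sigma;\F).
\]
Next, let $C$ be the projective cubic $v^2=u^3$ over $\F$. It has two smooth rational points, the point $p$ at infinity and $q=(1,1)$. The line bundle $\tau=\cO(p-q)$ has order two. For $\eta\in\{0,1\}$ there is a unique stable vector bundle $\E(\alpha,\beta,\eta)$ on $C$ with
\[
    \text{rank }\alpha,\qquad \text{determinant }\;\cO(\beta p)\otimes\tau^{\eta+\alpha-1},
\]
see Lemma \ref{lemma:stable}. For a bundle $\E$ on $C$, set $h^\ast(\E)=\dim H^0(C,\E)+\dim H^1(C,\E)$.

\begin{theorem}\label{thm:main}
Let $Y$ be Seifert fibered as above. If $\lambda=\sum\eta_ih_i$, set $\E=\bigotimes_i\E(\alpha_i,\beta_i,\eta_i)$. Then
\begin{equation}
    \dim \I(Y,\lambda)=\sum_{k=0}^m\binom{m}{k}\;h^\ast\Big(\E\otimes\cO\big((2m-4k)p\big)\Big).\label{eq:main}
\end{equation}
If $\lambda$ has non-zero image in $H_1(\Sigma;\F)$, then $\dim\I(Y,\lambda)=2^{m+1}\alpha_1\cdots\alpha_r$.
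\end{theorem}

\noindent Each term in (\ref{eq:main}) is found from the rank of a matrix over $\F$, see Section \ref{sec:ex}.

The instanton homology of Seifert spaces has been studied since the work of Fintushel and Stern \cite{fs-seifert}. In characteristic zero, Alfieri, Baldwin, Dai and Sivek \cite{abds} identified $\I$ with Heegaard Floer homology for Seifert rational homology spheres, Chen and Scaduto \cite{cs} treated a surface times a circle, and Li and Ye \cite{ly-formulae} treated non-trivial circle bundles. These methods use eigenspace decompositions or connected sum formulas that require 2 to be invertible. The mod 2 theory really is different: Bhat \cite{bhat} found 2-torsion already for the Poincar\'e sphere. For surgeries on knots in $S^3$, the mod 2 dimensions obey formulas due to Li and Ye \cite{ly-fields} and to Ghosh and Miller Eismeier \cite{gme}. We know of no earlier mod 2 computation for general Seifert spaces, even for Brieskorn spheres.

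The argument for $\Sigma=S^2$ runs as follows. As in Baldwin and Sivek's work \cite{bs-conc}, we study all integer surgeries on a knot at once. Connected sum of knots gives a product on their instanton homologies. For the unknot the result is a ring, which turns out to be the homogeneous coordinate ring of $C$. A regular fiber in a Seifert space gives a module over this ring, hence a vector bundle on $C$, and connected sum becomes tensor product. The bundle is determined by large surgeries, where the instanton homology is as small as possible. Floer's exact triangle then recovers all the other surgeries from it.

\vspace{.3cm}
\noindent\textbf{Changing the base surface.} The binomial sum in (\ref{eq:main}) is a special case of a general fact. Let $M$ be any compact, connected, oriented 3-manifold with torus boundary, and let $\mer,\lon$ be a basis of $H_1(\partial M)$. Write $M_n$ for the Dehn filling along $\lon+n\mer$. More generally, form $M_n(\Sigma)$ by gluing to $M$ the circle bundle with oriented total space over $\Sigma$ minus a disk, matching the fiber with $\mer$ and the boundary of a section with $\lon+n\mer$.

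\begin{theorem}\label{thm:base}
For every such $M$, every one-cycle $\lambda\subset M$ and every integer $n$, we have
\[
    \dim\I(M_n(\Sigma),\lambda)=\sum_{k=0}^m\binom{m}{k}\dim\I(M_{n+2m-4k},\lambda).
\]
\end{theorem}

\noindent Scaduto and Stoffregen \cite{ss} showed that flat connections with Klein-four holonomy govern the 2-divisibility of the Casson invariant of an admissible bundle. They worked this out for Seifert spaces, and observed that these connections persist as generators of the Floer complex. Theorem \ref{thm:base} shows the effect of one such connection on the homology. Its proof rests on the single value $\dim\I(S^3/Q_8)=6$, which exceeds $|H_1|=4$. The only irreducible flat $SU(2)$ connection on this manifold has Klein-four adjoint holonomy.

\vspace{.3cm}
\noindent\textbf{Example 1.} Let $Y_{k,l}$ have invariants $(S^2;(1,-1),(2,1),(k,1),(l,1))$. If $k,l\geq3$, then
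\[
    \dim\I(Y_{k,l},\lambda)=(k-2)(l-2)+4
\]
for every $\lambda$. This gives 7 for the Poincar\'e sphere $Y_{3,5}$ and 9 for the Brieskorn sphere $Y_{3,7}$. The rational dimensions are 1 and 3.

\vspace{.3cm}
\noindent\textbf{Example 2.} The prism manifolds $Y_{2,l}$ have $|H_1|=4$. For $\lambda=0$ the dimension is $2l$ when $l\geq 3$, and it is 6 for $Y_{2,2}=S^3/Q_8$. If $\lambda$ is a fiber of order two, the dimension is 4. Thus the dependence on the bundle is unbounded, even among spherical space forms.

\vspace{.3cm}
\noindent\textbf{A surface times a circle.} A line bundle of degree $d\neq0$ on $C$ has $h^\ast=|d|$, while $h^\ast(\cO)=2$ and $h^\ast(\tau)=0$. Using $\sum_k\binom{2g}{k}|g-k|=g\binom{2g}{g}$, we obtain the following.

\begin{corollary}\label{cor:product}
If $\Sigma$ is orientable of genus $g$, then
\[
    \dim\I(\Sigma\times S^1,\,\mathrm{pt}\times S^1)=4g\binom{2g}{g},\qquad \dim\I(\Sigma\times S^1,0)=(4g+2)\binom{2g}{g}.
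\]
\end{corollary}

\noindent In the first case, the critical set of the Chern--Simons functional consists of two copies of
\[
    N_g=\Big\{(A_i,B_i)\in SU(2)^{2g}:\;\textstyle\prod[A_i,B_i]=-1\Big\}.
\]
Newstead \cite{newstead} computed the Betti numbers of $N_g$ away from characteristic 2. Scaduto and Stoffregen \cite{ss-newstead} conjectured formulas in characteristic 2, with total $2g\binom{2g}{g}$. A finite-dimensional analogue of Theorem \ref{thm:base} determines these numbers.

\begin{prop}\label{prop:newstead}
The mod 2 Poincar\'e polynomial of $N_g$ is $P(t)+t^{6g-3}P(t^{-1})$, where
\[
    P(t)=\sum_{k=0}^{g-1}\binom{2g}{k}t^{3k}\,\frac{1-t^{4(g-k)}}{1-t^2}.
\]
\end{prop}

\noindent The total is as they predicted. So mod 2, and in contrast with the rational case \cite{cs}, the framed instanton homology is as large as the homology of the critical set.

\vspace{.3cm}
\noindent\textbf{Discussion.} Recovering a cubic curve from a Floer-theoretic ring is an idea from mirror symmetry for the torus, see Lekili and Perutz \cite{lp}. Our tensor product plays the role of the merge operation of Hanselman and Watson \cite{hw} in bordered Heegaard Floer theory. Cubic curves also govern the blow-up formula of Fintushel and Stern \cite{fs-blowup}. The equation we meet is the mod 2 reduction of a nodal cubic, which suggests that the 2-torsion in $\I$ records the degeneration of a node to a cusp. We do not prove an integral statement of this kind, and we do not compute the $\Z/4$-grading.

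\vspace{.3cm}
\noindent\textbf{Outline.} Section \ref{sec:background} lists the facts from gauge theory that we use. Section \ref{sec:modules} defines the product, and Section \ref{sec:cubic} finds the curve. The case $\Sigma=S^2$ of Theorem \ref{thm:main} is proved in Section \ref{sec:genus0}. In Section \ref{sec:base} we prove Theorem \ref{thm:base} and the rest of Theorem \ref{thm:main}. Section \ref{sec:ex} contains the computations for the examples, which depend only on Section \ref{sec:genus0}, and the proof of Proposition \ref{prop:newstead}.

\section{Framed instanton homology}\label{sec:background}

The group $\I(Y,\lambda)$ is the homology of a finitely generated free complex over $\Z$ with a relative $\Z/4$-grading, so it is defined with any coefficients. We use the following facts. References are \cite{scaduto} and \cite[\S5]{km}, and \cite{bs-lspace,fs-blowup} for $\mu$-classes and blow-ups. The triangle is due to Floer \cite{floer}.

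\begin{itemize}
\item[(I1)] A cobordism with a bundle, and with a framed path joining the basepoints, induces a homogeneous map. These maps are well-defined and functorial up to sign. Over $\Q$ one may also insert classes $\mu(S)$, for $S$ in the second homology of the cobordism. Each insertion is linear in $S$ and changes the degree by 2.

\item[(I2)] Over a field, the dimension of $\I(Y,\lambda)$ does not depend on the orientation of $Y$. The Euler characteristic is $\pm|H_1(Y;\Z)|$ when $b_1(Y)=0$. We have $\I(S^3;\Z)=\Z$, and $\I(Y,\lambda)=0$ if $\lambda$ has odd intersection with an embedded sphere.

\item[(I3)] There is a K\"unneth map $\I(Y,\lambda)\otimes\I(Y',\lambda')\to\I(Y\#Y',\lambda+\lambda')$, defined over $\Z$ and an isomorphism over a field. It is induced by an excision cobordism supported in the $T^3$ summands. It is therefore natural for split cobordisms, with or without $\mu$-classes.

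\item[(I4)] Let $M$ have torus boundary and let $\lambda\subset M$. Let $Y_1,Y_2,Y_3$ be the fillings along the slopes $\infty,0,1$ of some oriented basis, with cores $h_1,h_2,h_3$. If $\eta_1+\eta_2+\eta_3$ is odd, then with any coefficients there is an exact triangle
\[
    \I(Y_1,\lambda+\eta_1h_1)\to\I(Y_2,\lambda+\eta_2h_2)\to\I(Y_3,\lambda+\eta_3h_3)\to\I(Y_1,\lambda+\eta_1h_1).
\]
The maps are induced by the 2-handle cobordisms, with bundles that are products over $M$.

\item[(I5)] Consider $([0,1]\times S^3)\#\overline{\mathbb{CP}}{}^2$, with exceptional sphere $e$. If $w_2(e)=0$, the induced map is $\pm1$, and it is $0$ with $\mu(e)$ inserted. If $w_2(e)=1$, the map is $0$, and it is $\pm1$ with $\mu(e)$ inserted.
\end{itemize}

\noindent The triangle is usually stated with a single core added. The other cases follow by adding a boundary-parallel curve to $\lambda$. In each cobordism of (I4) the complement of $[0,1]\times M$ is a 4-ball, so the bundle is determined by its restrictions to the two ends. All of our cobordisms are products near the basepoint.

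Call $(Y,\lambda)$ \emph{minimal} if $b_1(Y)=0$ and $\I(Y,\lambda)$ has dimension $|H_1(Y;\Z)|$ over every field. The integral homology is then free, and the mod 2 homology is its reduction. Suppose two terms of a triangle are minimal, and $|H_1|$ for the third is the sum of the other two. Then (I2) shows that the third term is minimal and that the triangle is a short exact sequence. In particular, lens spaces and their connected sums are minimal for every $\lambda$.

\section{Knots and their surgery modules}\label{sec:modules}

By a \emph{knot} we mean an oriented framed knot $K\subset Y$, together with a one-cycle $\lambda$ in its exterior. Let $\mer$ be the meridian. For $n\in\Z$ and $\epsilon,\delta\in\Z/2$ set
\[
    A_n^\epsilon(K)=\I(Y_n(K),\lambda+\epsilon\mer),\qquad A_\infty^\delta(K)=\I(Y,\lambda+\delta K).
\]
We abbreviate $A_n^0$ to $A_n$. Note that $\mer$ is isotopic to the core of every integer filling.

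We describe cobordisms by Kirby diagrams in which each component has a label in $\Z/2$, namely the value of $w_2$ on its handle. The cycle in the boundary is the sum of the meridians of the components labelled 1, and labels add under handle slides. Define four maps by attaching handles:

\begin{itemize}
\item For $i\in\Z/2$, the map $x_i:A_n^\epsilon\to A_{n+1}^{\epsilon+i}$ is given by a $(-1)$-framed meridian $e_i$ with label $i$.
\item The map $\ev_\delta:A_n^\epsilon\to A_\infty^\delta$ is given by a $0$-framed meridian with label $\delta$.
\item The product $\star:A_n^\epsilon(K)\otimes A_{n'}^{\epsilon'}(K')\to A_{n+n'}^{\epsilon+\epsilon'}(K\#K')$ is the K\"unneth map followed by a handle along the band sum $c$ of the two meridians, with framing $0$ and label $0$.
\item Over $\Q$, the map $z:A_n^\epsilon\to A_{n+2}^{\epsilon+1}$ is given by attaching $e_0$ and $e_1$ and inserting $\mu(S)$, where $S=e_0-e_1$ is the evident sphere.
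\end{itemize}

\noindent The outgoing ends are identified by blowing down, or by cancelling a component against a $0$-framed meridian. For $\star$ one first slides $K$ over $K'$. Each identification is the identity outside a handlebody of genus one or two. A diffeomorphism of a handlebody fixing the boundary is isotopic to the identity, and a handlebody has no second homology. So the identifications, including those of the bundles, do not depend on the Kirby moves chosen.

By (I4) we have exact triangles
\begin{equation}
    A_{n-1}^{\epsilon}\xrightarrow{\;x_i\;}A_n^{\epsilon+i}\xrightarrow{\;\ev_{i+1}\;}A_\infty^{i+1}\longrightarrow A_{n-1}^\epsilon.\label{eq:triangle}
\end{equation}
We mostly use $i=0$, and write $\ev=\ev_1$. If $r_n$ is the rank of $\ev$ on $A_n$, exactness gives
\begin{equation}
    \dim A_n-\dim A_{n-1}=2r_n-\dim A_\infty^1.\label{eq:step}
\end{equation}
Let $U$ be the unknot in $S^3$, and let $\one\in A_0(U)=\I(S^1\times S^2)$ be the image of the generator of $\I(S^3)$ under the 1-handle cobordism.

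\begin{lemma}\label{lemma:rules}
The following hold up to sign. They hold over $\Q$ when $z$ is involved, and with any coefficients otherwise.
\begin{itemize}
\item[(a)] The maps $x_0,x_1,z$ commute. Each of them satisfies $f(a\star b)=f(a)\star b=a\star f(b)$.
\item[(b)] $\ev_\delta(a\star b)=\ev_\delta(a)\otimes\ev_\delta(b)$.
\item[(c)] $\ev_\delta\circ x_\delta=\ev_\delta\circ z=\ev_\delta$, and $\ev_\delta\circ x_{\delta+1}=0$.
\item[(d)] $a\star\one=a$ and $\ev_\delta(\one)=1$.
\item[(e)] All four maps commute with maps induced by cobordisms supported in the knot exteriors.
\end{itemize}
\end{lemma}

\begin{proof}
Part (e) and the first claim of (a) follow by reordering handles, using (I1) and (I3). Sliding a meridian of $K$ over $c$ turns it into a meridian of $K'$ with the same framing and label. Sliding both $e_0$ and $e_1$ preserves the class $S$. This proves (a).

For (b), slide $c$ over the $0$-framed meridian of $K$. It becomes a $0$-framed meridian of $K'$ with label $\delta$, so the cobordism is split. For (c), slide $e_i$ over the $0$-framed meridian. It becomes a split $(-1)$-framed unknot with label $i+\delta$, and (I5) applies. In the case of $z$ we get two exceptional spheres with different labels, and $S$ is their difference. In (d), the 2-handle cancels the 1-handle.
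\end{proof}

\noindent In particular, any monomial $f$ in $x_0,x_1,z$ acts by
\begin{equation}
    f(a)=\pm\, a\star f(\one).\label{eq:local}
\end{equation}

\section{The unknot and the cubic}\label{sec:cubic}

Let $R_n^\epsilon=A_n^\epsilon(U)$ for $n\geq1$, and let $R$ be the sum of these spaces and $\F\cdot\one$. The lens spaces involved are minimal. So for $n\geq2$ we have short exact sequences, over $\Z$ as well as $\F$:
\begin{equation}
    0\to A_{n-1}^\epsilon(U)\xrightarrow{\;x_0\;}A_n^\epsilon(U)\xrightarrow{\;\ev\;}\I(S^3)\to0.\label{eq:lens}
\end{equation}

\begin{lemma}
The rational class $z(\one)\in A_2^1(U)$ is integral.
\end{lemma}

\begin{proof}
Over $\Z$ we have $A_2^1(U)\cong\Z^2$. The class $x_1(\one)$ generates $A_1^1(U)$, since its image under $\ev$ is $\pm1$. So $x_0x_1(\one)$ generates the kernel of $\ev$ in (\ref{eq:lens}). The class $z(\one)$ is non-zero, and its degree differs from that of $x_0x_1(\one)$ by 2. Hence $\ev$ maps the integral summand in the degree of $z(\one)$ isomorphically onto $\Z$. Now use $\ev(z(\one))=\pm1$.
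\end{proof}

Call a knot \emph{tame} if $(Y_n(K),\lambda+\epsilon\mer)$ is minimal for both $\epsilon$ and all large $n$. By (\ref{eq:local}), the map $z$ preserves the integral lattices in this range, and so it reduces mod 2. The identities of Lemma \ref{lemma:rules} also reduce mod 2 whenever the manifolds involved are minimal. From now on we work over $\F$, where the signs disappear.

\begin{lemma}\label{lemma:ring}
After possibly replacing $z$ by $z+x_0x_1$, the map $f\mapsto f(\one)$ is an isomorphism
\[
    \F[x_0,x_1,z]\big/\big(z^2+(x_0+x_1)^4\big)\;\cong\;R.
\]
\end{lemma}

\begin{proof}
The class $x_i(\one)$ spans $R_1^i$, because $\ev_i$ sends it to 1. For $n\geq2$, the monomials $x_1^n$ and $x_1^{n-2}z$ have different values of $\epsilon$, and $\ev$ sends each to 1. Induction with (\ref{eq:lens}) shows that the monomials $x_0^ix_1^j$ and $x_0^ix_1^jz$ give a basis of $R$. Thus in $R_4^0$ we can write
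\[
    z^2=c_0x_0^4+c_1x_1^4+c_2x_0^2x_1^2+c_3x_0x_1z.
\]
Applying $\ev_0$ and $\ev_1$ gives $c_0=c_1=1$. All monomials are homogeneous for the $\Z/4$-grading. The classes $z^2$ and $x_0x_1z$ come from one cobordism, with two insertions and one insertion respectively. Their degrees differ by 2, so $c_3=0$. The substitution removes $c_2$.
\end{proof}

The subring $R^0$ is generated by $x_0$, $x_1^2$ and $x_1z$, of degrees 1, 2 and 3, with the one relation
\[
    (x_1z)^2=x_1^2\,(x_1^2+x_0^2)^2.
\]
This is a Weierstrass equation. With $u=(x_1^2+x_0^2)/x_0^2$ and $v=u+x_1z/x_0^3$ it reads $v^2=u^3$. Therefore
\[
    R^0=\bigoplus_{n\geq0}H^0(C,\cO(np)).
\]
The section $x_0$ has divisor $p$, and $x_1^2$ has divisor $2q$. By Serre's theorem, a finitely generated graded $R^0$-module $A$ determines a coherent sheaf $\cF$ on $C$, with $A_n=H^0(C,\cF(np))$ for large $n$. For example, multiplication by $x_1$ identifies $R^1$ with the ideal $(x_1^2,x_1z)$ of $q$, shifted by one degree. So the sheaf of $R^1$ is $\tau$.

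By (\ref{eq:local}), the relation of Lemma \ref{lemma:ring} holds on the large surgeries of every tame knot $K$. Thus $\bigoplus_{n\gg0}A_n(K)$ is a graded $R^0$-module. When it is finitely generated, we write $\cF(K)$ for its sheaf.

\section{The argument in genus zero}\label{sec:genus0}

We begin with the stable bundles. The degree of a torsion-free sheaf on $C$ is its Euler characteristic, and its slope is the degree divided by the rank. A reduced fraction $s=\beta/\alpha$ with $\alpha\geq2$ has \emph{parents} $s'=\beta'/\alpha'<s<s''=\beta''/\alpha''$, determined by
\[
    (\alpha,\beta)=(\alpha',\beta')+(\alpha'',\beta''),\qquad \alpha'\beta''-\alpha''\beta'=1,\qquad \alpha',\alpha''>0.
\]
Every fraction strictly between $s'$ and $s''$ has denominator at least $\alpha$. We say that a bundle has \emph{type $s$} if it has rank $\alpha$ and degree $\beta$. The next lemma is well known, cf.\ \cite{atiyah,bd}. We include a proof because our ground field is $\F$.

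\begin{lemma}\label{lemma:stable}
Let $\E'$ and $\E''$ be stable bundles of types $s'$ and $s''$. There is a unique non-split extension $0\to\E'\to\E\to\E''\to0$, and it is stable. There is exactly one stable bundle of type $s$ with any given determinant of degree $\beta$.
\end{lemma}

\begin{proof}
We have $\mathrm{Hom}(\E'',\E')=0$, so $\mathrm{Ext}^1(\E'',\E')=\F$ by Riemann--Roch. If $\E$ is not stable, it has a stable subsheaf of rank less than $\alpha$ and slope at least $s$. This maps non-trivially to $\E''$, so its slope is at most $s''$, and hence equal to $s''$. The map is then an isomorphism, and the extension splits. This proves the first claim, and existence follows by induction.

For uniqueness, let $\E$ be stable of type $s$, and fix $\E'$. Riemann--Roch gives a non-zero map $\E'\to\E$. Its image and the saturation of its image have rank less than $\alpha$ and slope in $[s',s)$, hence slope $s'$. So the map is injective with torsion-free cokernel. The cokernel has finite projective dimension, so it is locally free. Its torsion-free quotients of smaller positive rank have slope greater than $s$, hence greater than $s''$. Thus the cokernel is stable, and by induction it is determined by $\det\E$. Finally, $\E$ is the non-split extension.
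\end{proof}

Let $K_s^\eta$ be the knot obtained from $U$ by $-1/s$ surgery on a meridian, with $\lambda$ equal to $\eta$ times the core of that surgery. If $s$ is an integer, then $A_n(K_s^\eta)=A_{n+s}^\eta(U)$. Consider
\begin{equation}
    K=K_{s_1}^{\eta_1}\#\cdots\#K_{s_r}^{\eta_r},\qquad s_i=\beta_i/\alpha_i.\label{eq:sum}
\end{equation}
It lies in a connected sum of lens spaces, so $\dim A_\infty^1(K)=\prod\alpha_i$. Its $0$-surgery is the Seifert space $(S^2;(\alpha_1,\beta_1),\ldots,(\alpha_r,\beta_r))$, with $\lambda=\sum\eta_ih_i$. For large $n$, its $n$-surgery has
\[
    |H_1|=\alpha_1\cdots\alpha_r\,(n+s_1+\cdots+s_r).
\]

\begin{lemma}\label{lemma:tensor}
The knot {\rm(\ref{eq:sum})} is tame, and $\cF(K)\cong\bigotimes_i\E(\alpha_i,\beta_i,\eta_i)$.
\end{lemma}

\begin{proof}
If all the $s_i$ are integers, this follows from Section \ref{sec:cubic}. Otherwise, choose a summand $K_s^\eta$ with $s\notin\Z$. Let $K'$ and $K''$ result from replacing it by $K_{s'}^{\eta'}$ and $K_{s''}^{\eta''}$, where $\eta'+\eta+\eta''$ is odd. By induction these are tame, and the orders of $H_1$ add. So $K$ is tame, and for large $n$ the triangle (I4) is a short exact sequence $0\to A_n(K')\to A_n(K)\to A_n(K'')\to0$. It is $R^0$-linear by Lemma \ref{lemma:rules}(e). Hence the module is finitely generated, and we obtain
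\begin{equation}
    0\to\cF(K')\to\cF(K)\to\cF(K'')\to0.\label{eq:ext}
\end{equation}
By induction, $\cF(K)$ is a vector bundle of rank $\prod\alpha_i$ and slope $\sum s_i$.

Suppose $r=1$. Inductively, the outer terms of (\ref{eq:ext}) are $\E(\alpha',\beta',\eta')$ and $\E(\alpha'',\beta'',\eta'')$. The determinant of $\cF(K)$ is as required, since
\[
    (\eta'+\alpha'-1)+(\eta''+\alpha''-1)\equiv\eta+\alpha-1\mod2.
\]
There is a second sequence (\ref{eq:ext}), in which both $\eta'$ and $\eta''$ are changed. If the first sequence splits, then $\E(\alpha'',\beta'',\eta'')$ is a subsheaf of $\cF(K)$. But by stability it has no non-zero map to either outer term of the second sequence. So the sequence does not split, and Lemma \ref{lemma:stable} identifies $\cF(K)$.

Finally, let $K_1$ and $K_2$ be knots of the form (\ref{eq:sum}). By Lemma \ref{lemma:rules}(a), the product induces a map
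\[
    \cF(K_1)\otimes\cF(K_2)\to\cF(K_1\#K_2)
\]
between vector bundles of equal rank and degree. For large $n$, the fiber of $\cF(np)$ at $p$ is $A_n/x_0A_{n-1}$. The map $\ev$ identifies this with $A_\infty^1$, as it is injective there and the dimensions agree. By Lemma \ref{lemma:rules}(b), our map is the K\"unneth isomorphism on the fiber at $p$. Its determinant is then a non-zero section of a line bundle of degree zero on an integral curve, so it vanishes nowhere.
\end{proof}

It remains to pass from large surgeries to all surgeries. The case $n=0$ of the next lemma, together with Lemma \ref{lemma:tensor}, is Theorem \ref{thm:main} for $\Sigma=S^2$.

\begin{lemma}
Let $K$ be as in {\rm(\ref{eq:sum})}, and let $\cF=\cF(K)$. Then $\dim A_n(K)=h^\ast(\cF(np))$ for every $n\in\Z$.
\end{lemma}

\begin{proof}
The commuting maps $x_0$ and $x_1^2$ are defined on every $A_n$. For $a\in A_n$ and large $j$, the elements $\sigma_0=x_0^{2j}a$ and $\sigma_1=x_1^{2j}a$ are sections of $\cF((n+2j)p)$ with $x_1^{2j}\sigma_0=x_0^{2j}\sigma_1$. Since $x_0$ and $x_1^2$ have no common zero, there is a unique section $\rho(a)$ of $\cF(np)$ with $\sigma_i=x_i^{2j}\rho(a)$. This defines linear maps
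\[
    \rho:A_n\to H^0(C,\cF(np)).
\]
They commute with $x_0$, and they are isomorphisms for large $n$. We have $\ev(a)=\ev(\sigma_1)$ by Lemma \ref{lemma:rules}(c), and $x_1^2$ is non-zero at $p$. Hence $\ev(a)=0$ if and only if $\rho(a)$ vanishes at $p$.

We claim that $\rho$ is always onto, by descending induction on $n$. Given a section $\sigma$ of $\cF(np)$, write $x_0\sigma=\rho(a')$ with $a'\in A_{n+1}$. Then $\ev(a')=0$, so $a'=x_0a$ by (\ref{eq:triangle}). It follows that $\rho(a)=\sigma$.

Write $h^0(n)=\dim H^0(C,\cF(np))$. We have shown that $r_n=h^0(n)-h^0(n-1)$. By (\ref{eq:step}), the function $\dim A_n$ has the same increments as
\[
    h^\ast(\cF(np))=2h^0(n)-\deg\cF-n\,\mathrm{rank}\,\cF.
\]
The two functions agree for large $n$, and so they agree for all $n$.
\end{proof}

\section{Including the base surface}\label{sec:base}

Let $J_\Sigma$ be the knot whose exterior is the circle bundle with oriented total space over $\Sigma$ minus a disk. Its meridian is the fiber, its framing is the boundary of a section, and $\lambda=0$. A connected sum of knots glues their exteriors along meridional annuli. So $J_\Sigma\#J_{\Sigma'}=J_{\Sigma\#\Sigma'}$, and if $K$ has exterior $M$, then $n$-surgery on $K\#J_\Sigma$ is $M_n(\Sigma)$.

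The basic case is $J=J_{\RP^2}$. Its exterior is the twisted interval bundle over the Klein bottle. This also fibers over the disk with two fibers of order two, each of which is a section over the core of the M\"obius band. In a Kirby diagram, $J$ is a $0$-framed meridian of the middle component of a chain of three unknots with framings $(-2,-1,-2)$.

Apply (I4) to the last component of the chain, with slopes $\infty,-2,-1$. Blowing down shows that the slope $\infty$ turns $J$ into the unknot with framing shifted by $2$. The slope $-1$ turns it into the unknot with framing shifted by $-2$. In both cases the core of the filling is twice the generator of $H_1$ of the unknot exterior, so it can be dropped from $\lambda$. All of this takes place in the exterior of $J$. For every knot $K$ we thus have an exact triangle
\begin{equation}
    A_{n-2}(K)\xrightarrow{\;\phi\;}A_{n+2}(K)\longrightarrow A_n(K\#J)\longrightarrow A_{n-2}(K).\label{eq:crosscap}
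\end{equation}
By Lemma \ref{lemma:rules}(d) and (e), the first map is determined by its value for the unknot:
\begin{equation}
    \phi(a)=\phi(a\star\one)=a\star\phi(\one),\qquad \phi(\one)\in R_4^0.\label{eq:phi}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:base}]
Take $K=U$ and $n=2$ in (\ref{eq:crosscap}). The first two terms have dimensions 2 and 4, by the genus zero case of Theorem \ref{thm:main}. The third is the homology of $S^3/Q_8$, which has dimension 6 by Example 2. Hence $\phi(\one)=0$, and by (\ref{eq:phi}) the map $\phi$ vanishes for every knot.

Write $d_\Sigma(n)=\dim\I(M_n(\Sigma),\lambda)$. Applying this vanishing to $K\#J_\Sigma$ gives
\begin{equation}
    d_{\Sigma\#\RP^2}(n)=d_\Sigma(n-2)+d_\Sigma(n+2).\label{eq:rec}
\end{equation}
By induction, the theorem holds for all non-orientable surfaces.

Now let $\Sigma$ be orientable, and let $\Delta(n)$ be the difference of the two sides of the theorem. Since the theorem holds for $\Sigma\#\RP^2$, equation (\ref{eq:rec}) gives
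\[
    \Delta(n-2)+\Delta(n+2)=0\quad\text{for all }n.
\]
On the other hand, $\dim A_n$ is an affine function of $n$ for large $n$, for any knot. Indeed, $\ev$ sends the elements $x_1^2$ and $x_1z$ of $R^0$ to 1. By Lemma \ref{lemma:rules}(b), the space $\ev(A_n)$ is then contained in both $\ev(A_{n+2})$ and $\ev(A_{n+3})$. So $r_n$ is eventually constant, and (\ref{eq:step}) applies. Thus $\Delta$ is anti-periodic and eventually affine, which forces $\Delta=0$.
\end{proof}

Formula (\ref{eq:main}) follows by applying Theorem \ref{thm:base} to the knot (\ref{eq:sum}). For the remaining bundles, call a knot $L$ \emph{null} if $A_\infty^0(L)=A_\infty^1(L)=0$. By (\ref{eq:triangle}), the maps $x_0$ and $x_1$ are then invertible, so $\dim A_n^\epsilon(L)$ is a constant $d(L)$. The connected sum of $L$ with any knot is again null.

\begin{lemma}\label{lemma:null}
If $L$ is null, then $d(L\#K_{\beta/\alpha}^\eta)=\alpha\,d(L)$.
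\end{lemma}

\begin{proof}
Let $K=K_{\beta/\alpha}^\eta$. We prove by induction on $\alpha$ both the formula and the claim that
\[
    \star:A_{n-j}(L)\otimes A_j(K)\to A_n(L\#K)
\]
is onto for large $j$. If $\alpha=1$, then $A_j(K)$ contains a monomial in $x_0$ and $x_1$, which acts invertibly. Otherwise, the product maps the short exact sequence for $K',K,K''$, tensored with $A_{n-j}(L)$, to the exact triangle for $L\#K'$, $L\#K$, $L\#K''$. It is onto at the two outer terms. It follows that $A_n(L\#K)\to A_n(L\#K'')$ is onto, so the triangle is short exact. Then the product is onto at the middle term as well.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
Let $\widehat J$ be the knot $J$ with $\lambda$ a fiber of order two. It lies in $S^1\times S^2$, where $\lambda$ generates $H_1$ and the knot is twice the generator. So $\widehat J$ is null over every field. Its 1-surgery is a lens space of order 4. Hence $\widehat J$ is tame, with $d(\widehat J)=4$.

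As before, (I4) gives a triangle (\ref{eq:crosscap}) with $\widehat J$ in place of $J$. Its first map is the product with some $f\in R_4^0$. Taking $K=U$ and counting dimensions, we see that $A_n(\widehat J)=R^0_{n+2}/fR^0_{n-2}$ for large $n$. So $f$ annihilates this module. Taking $K=\widehat J$ now gives $d(\widehat J\#\widehat J)=8$.

Suppose that $\lambda$ has non-zero image in $H_1(\Sigma;\F)$, and represent this image by a simple closed curve $\gamma$. Write $Y$ as $0$-surgery on the connected sum of (\ref{eq:sum}) with $J_\Sigma$, now carrying the cycle $\lambda$. This knot is null by (I2), since the $\infty$-filling turns each non-separating arc in the punctured base into a sphere. By Theorem \ref{thm:base}, replacing $\Sigma$ by $\Sigma\#\RP^2$ doubles both sides of the desired formula.

After this replacement, $\gamma$ is either one-sided or meets a one-sided curve exactly once. So it is the core of a M\"obius band, or it is homologous to the sum of two such cores in a punctured Klein bottle. Thus the knot is a connected sum of one or two copies of $\widehat J$, a knot of the form (\ref{eq:sum}), and some $J_{\Sigma'}$. The values 4 and 8, Lemma \ref{lemma:null} and Theorem \ref{thm:base} give the dimension $2^{m+1}\alpha_1\cdots\alpha_r$.
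\end{proof}

\section{Examples and properties}\label{sec:ex}

\noindent\textbf{Bundles as matrices.} Parametrize $C$ by $(u,v)=(t^2,t^3)$. The cusp is at $t=0$, and the functions regular there are those with $f'(0)=0$. Given a graded vector space $V=\bigoplus V_d$ and an endomorphism $T$, let $\E(V,T)$ be the sheaf of sections $f$ of $\bigoplus V_d\otimes\cO_{\mathbb{P}^1}(d\cdot\infty)$ satisfying
\[
    f'(0)=Tf(0).
\]
This is a vector bundle on $C$, and every vector bundle on $C$ has this form. Its determinant is $\cO(ep)\otimes\tau^{\mathrm{tr}\,T}$, where $e=\sum d\dim V_d$. Tensor product corresponds to $T\otimes1+1\otimes T'$. The component of a global section in $V_d$ is a polynomial of degree at most $d$, so
\begin{equation}
    \dim H^0(\E(V,T))=\sum_{d\geq2}(d-1)\dim V_d+\dim\{w\in V_{\geq0}:\;Tw\in V_{\geq1}\}.\label{eq:h0}
\end{equation}
Matrices for all the stable bundles can be built from Lemma \ref{lemma:stable}. See \cite{bd} for normal forms.

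For degree one and rank $\alpha\geq2$, take
\[
    V=\F[a]/\big(a^{\alpha-1}(a+\theta)\big),\qquad V_1=\F\cdot1,\qquad V_0=(a),\qquad T=a.
\]
This bundle is stable. To see this, let $\cG$ be a saturated subsheaf of rank $k$, spanning a subbundle $\widetilde\cG$ of $\cO(1)\oplus\cO^{\alpha-1}$ on $\mathbb{P}^1$. The equation at the cusp imposes at least $k$ conditions on sections of $\widetilde\cG$, so $\deg\cG\leq\deg\widetilde\cG\leq1$. If $\deg\cG=1$, then $\widetilde\cG$ comes from a $T$-invariant subspace of $V$ containing $1$, and so $k=\alpha$. As $\mathrm{tr}\,T=\theta$, the bundle is $\E(\alpha,1,\eta)$ with $\theta=\eta+\alpha-1$.

\vspace{.3cm}
\noindent\textbf{Three exceptional fibers.} For the manifold $Y_{k,l}$, the space $V$ is a tensor product of three such algebras, in variables $a,b,c$ and of dimensions $2,k,l$. A monomial involving $j$ distinct variables lies in $V_{2-j}$. We have $a^2=\theta a$ and $T=a+y$, where $y=b+c+\text{constant}$.

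An element of $V_{\geq0}$ has the form $w_0+aw_1$. Here $w_0$ is any polynomial in $b$ and $c$, and $w_1=\kappa_1+P(b)+Q(c)$, where $P$ and $Q$ have no constant term. We compute
\[
    T(w_0+aw_1)=yw_0+a\big(w_0+(y+\theta)w_1\big).
\]
This lies in $V_{\geq1}$ exactly when $w_0=\kappa_0+(y+\theta)w_1$ for a constant $\kappa_0$, and $y(y+\theta)w_1$ has no terms involving both $b$ and $c$. The polynomial $\psi(t)=t^2+\theta t$ is additive in characteristic 2, so the last condition is
\[
    \psi(b)Q(c)=P(b)\psi(c).
\]
Let $\nu$ be the dimension of the space of solutions $(P,Q)$. By (\ref{eq:h0}) we have $\dim H^0=3+\nu$. The bundle has degree $2k+2l-kl$, and so
\[
    \dim\I(Y_{k,l},\lambda)=(k-2)(l-2)+2+2\nu.
\]
Now $\psi(b)=0$ exactly when $k=2$ and the fibers corresponding to $a$ and $b$ have the same $\eta$. The same holds for $c$. If $\psi(b)$ and $\psi(c)$ are both non-zero, then $\nu=1$. If only $\psi(b)$ vanishes, then $\nu=l-1$. If both vanish, then $\nu=2$. This gives Examples 1 and 2.

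\vspace{.3cm}
\noindent\textbf{Flat connections on a surface.} In the following proof, convolution of sheaves on $G=SU(2)$ takes the place of the connected sum of knots.

\begin{proof}[Proof of Proposition \ref{prop:newstead}]
Consider bounded complexes of sheaves of $\F$-vector spaces on $G$ that are constructible with respect to $\{1\}$ and its complement. They are generated by the constant sheaf $\F_G$ and the skyscraper $\delta$ at $1$, and so they are closed under convolution.

The complement of $1$ is contractible, and the link of $1$ is $S^2$. So an object is determined by its stalk cohomologies $W_1$ at $1$ and $W_{-1}$ at $-1$, together with a graded map
\[
    W_1\to W_{-1}\otimes H^\ast(S^2).
\]
Degree by degree, these data form a representation of zigzag quivers. The indecomposable objects are therefore intervals. An interval is determined up to shift by $(\dim W_1,\dim W_{-1})$, provided these two numbers differ.

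Let $j$ be the inclusion of $G\setminus\{1\}$, and let $\sigma=Rj_\ast\F$. The stalk of $\sigma\ast\cG$ at $-1$ is the cohomology of $\cG$ over $G\setminus\{-1\}$, which is the stalk of $\cG$ at $1$. Global cohomology is multiplicative under convolution. It follows that $\sigma\ast j_!\F=\delta[-3]$. So $\sigma$ is invertible, and each power $\sigma^n$ is indecomposable, with global cohomology $\F$ in degree $0$. We have exact triangles
\[
    \sigma^n[-3]\to\F_G\to\sigma^{n+1}.
\]
They show that for $n>0$ the stalk of $\sigma^n$ at $-1$ has generators in degrees $0,2,\ldots,2n-2$, and that of $\sigma^{-n}$ has generators in degrees $-3,-5,\ldots,-2n-1$. In particular, the two stalks of $\sigma^n$ have dimensions $(|n+1|,|n|)$ for all $n$.

Let $\cG$ be the direct image of $\F$ under the commutator map $G^2\to G$. Then $H^\ast(N_g;\F)$ is the stalk of $\cG^{\ast g}$ at $-1$. Away from $1$ the commutator map is a proper submersion, and its fiber over $-1$ is a single free $SO(3)$-orbit. The preimage $Z$ of a ball around $1$ is thus a connected 6-manifold with boundary $SO(3)\times S^2$, on which $SO(3)$ acts diagonally.

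Let $x\in H^1(SO(3))$ and $y\in H^2(S^2)$ be the generators. The kernel of restriction to an orbit in $\partial Z$ is the ideal $(y+x^2)$. The orbit is null-homotopic in $Z$, because $Z$ contains a fixed point. The image of $H^\ast(Z)$ in $H^\ast(\partial Z)$ has dimension 4 by Poincar\'e--Lefschetz duality, and it misses the top class. So this image is spanned by
\[
    1,\qquad y+x^2,\qquad yx^2,\qquad yx+x^3.
\]
The first three classes give an indecomposable summand of $\cG$ with stalk dimensions $(3,2)$. The last gives one with dimensions $(1,2)$. The kernel gives shifts of $\delta$. Comparing with $H^\ast(G^2)$, we obtain
\[
    \cG\cong\sigma^2\oplus\delta[-3]^{\oplus2}\oplus\sigma^{-2}[-6].
\]
Hence $\cG^{\ast g}$ is the sum of $\binom{2g}{k}$ copies of $\sigma^{2(g-k)}[-3k]$, for $0\leq k\leq2g$. Taking the stalk at $-1$ gives the stated polynomial.
\end{proof}

\end{document}
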